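\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\ep}{\varepsilon}

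\begin{document}

\title{Superselection sectors and ground state degeneracy on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of anyon superselection sectors of a two-dimensional quantum spin system in infinite volume equals its topological degeneracy on large tori of suitable size. The state is only assumed to be pure, translation invariant, and rapidly clustering in trace norm. We show that it has a finite number $N$ of sectors, and that the vectors on a torus that look locally like it form, up to superpolynomially small errors, a space of dimension at most $N$. The dimension is exactly $N$ whenever $N!$ divides the side length. No exact solvability, Haag duality, Markov property or gapped boundary is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Topological order in two dimensions is expected to show itself in two ways. On the plane there are anyonic excitations, and on a torus there are several ground states that no local measurement can tell apart \cite{WN,Kit03,LW}. Topological field theory predicts that the number of these ground states is the number of anyon types.

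Anyon types now have a precise definition, as superselection sectors of a state in infinite volume \cite{Naa,CNN,Oga}. Bols, Kj\ae r and Moon \cite{BKM} constructed four such sectors for the double semion state and computed their fusion and braiding. Complete lists of sectors are known for quantum double and Levin--Wen models \cite{BV,BK}. This theory is built on infinite cones in the plane and makes no statement about finite systems. To our knowledge, the predicted equality has been verified only where both numbers can be computed separately: for solvable models \cite{BK,Kir} and, through stability theorems, for their perturbations \cite{BHM,CNN}.

The closest general results belong to the entanglement bootstrap \cite{SKK}, in which anyon types are the extremal states on an annulus that look locally like the ground state. Kato and Ogata \cite{KO} connect this framework to superselection theory, and Kim, Kitaev and Ranard \cite{KKR} give a version of it that is invariant under finite depth circuits. These works postulate that the state can be extended exactly by local channels. Exact axioms do not survive perturbations with tails and are not expected to cover chiral phases; the approximate setting is left open in \cite{KKR}. Even with the axioms granted there is a second difficulty, pointed out by Shi \cite{Shi}. A loop around an anyon has turning number one, a loop around a flat torus has turning number zero, and neither can be deformed into the other.

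In this paper we prove the equality for every pure, translation invariant state that clusters rapidly in trace norm (Theorem \ref{thm:main}). Local extendibility is derived rather than assumed, and the states on the torus are constructed from the state on the plane. As a consequence, any gapped Hamiltonian whose ground spaces on tori look locally like such a state has the predicted degeneracy (Corollary \ref{cor:ham}). The clustering property itself remains a hypothesis: we do not derive it from a spectral gap.

Section \ref{sec:result} gives the setting and the result. Section \ref{sec:surfaces} develops approximate versions of the basic tools of \cite{SKK,KKR}, using Kitaev's theorem on almost idempotent channels in the way he proposed in \cite{Kit24}. Section \ref{sec:dhr} identifies the sectors of a planar loop with superselection sectors. In Section \ref{sec:torus} we overcome the turning number obstruction by letting a planar loop and a straight loop cross on a punctured torus. Immersed punctured tori were used in the entanglement bootstrap in \cite{SHM}.

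The appendices derive local extendibility from clustering and translation invariance. The first bounds conditional mutual informations, by an argument related to that of \cite{BPT}. The second turns these bounds into superpolynomially accurate statements, by an iteration in the spirit of the martingale method \cite{Nac}.

\section{Sectors and degeneracy}\label{sec:result}

\subsection{Setup}

\subsubsection{Algebra of observables and state}
Each site of $\Z^2$ carries a matrix algebra $M_d$ with $d\ge2$. Let $\cA_X$ be the quasi-local algebra of $X\subset\Z^2$ and $\cA=\cA_{\Z^2}$. Distances are taken in the sup norm, and $XY$ denotes a disjoint union. We fix a pure, translation invariant state $\omega$ on $\cA$, with GNS triple $(\pi_1,\cH,\Omega)$ and reduced density matrices $\omega_X$. Periodic states are included by grouping sites. We make one further assumption.

\begin{assumption}\label{ass}
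There is a function $f$, decaying faster than any power, such that for all disjoint finite sets $X,Y$,
\begin{equation}\label{eq:cluster}
\|\omega_{XY}-\omega_X\otimes\omega_Y\|_1\le\sum_{x\in X,\,y\in Y}f(|x-y|).
\end{equation}
\end{assumption}

We indicate its scope; nothing below depends on these comments. The assumption holds for states that factorize exactly over separated sets, such as product states and Levin--Wen states. It then holds for their images under quasi-local automorphisms \cite{BMNS}: delete the terms of the generator near the points equidistant from $X$ and $Y$, and apply the Lieb--Robinson bound. It also passes from a stack $\omega\otimes\omega'$ to $\omega$. It therefore covers every state that can be stacked into a Levin--Wen phase. Chiral phases are expected to be of this kind, with $\omega'$ the complex conjugate of $\omega$.

\subsubsection{Superselection sectors}
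Cones are as in \cite{BKM}, with arbitrary apex and opening angle in $(0,2\pi)$.

\begin{definition}
A \emph{superselection sector} is a unitary equivalence class of irreducible representations $\pi$ of $\cA$ such that $\pi|_{\cA_{\Lambda^c}}\simeq\pi_1|_{\cA_{\Lambda^c}}$ for every cone $\Lambda$. We denote the number of superselection sectors by $N$.
\end{definition}

\subsection{Main result}
Let $\T_L=(\Z/L\Z)^2$. A quantity is \emph{negligible} if it is $O(L^{-p})$ for every $p$. For $0<\theta\le1/2$, we say that unit vectors $\Psi_L\in(\C^d)^{\otimes\T_L}$ \emph{look like $\omega$ at scale $\theta L$} if the trace distance between $(\Psi_L)_Q$ and $\omega_Q$ is negligible, uniformly over squares $Q$ of side $\theta L$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass} the number $N$ is finite, and there are subspaces $\cV_L\subset(\C^d)^{\otimes\T_L}$ with the following properties.
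\begin{enumerate}
\item The unit vectors of $\cV_L$ look like $\omega$ at scale $L/2$.
\item If $\Psi_L$ look like $\omega$ at scale $\theta L$ for some $\theta>0$, then $\operatorname{dist}(\Psi_L,\cV_L)$ is negligible.
\item For all large $L$ we have $\dim\cV_L\le N$, and $\dim\cV_L=N$ if $N!$ divides $L$.
\end{enumerate}
\end{theorem}

Some divisibility condition is necessary. Wen's plaquette model \cite{Wen} has $N=4$, but only two ground states when $L$ is odd.

\begin{corollary}\label{cor:ham}
Let $H_L$ be the Hamiltonians on $\T_L$ of a translation invariant finite range interaction. Suppose that a group of lowest eigenvalues of $H_L$ is separated from the rest of the spectrum by at least $L^{-q}$, for some $q\geq 0$. Suppose also that the unit vectors of the corresponding spectral subspace $\cK_L$ look like $\omega$ at scale $\theta L$, for some $\theta>0$. Then $\dim\cK_L\le N$ for all large $L$, with equality if $N!$ divides $L$.
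\end{corollary}

\begin{proof}
By (2), $\dim\cK_L\le\dim\cV_L$ for large $L$. Up to negligible errors, all unit vectors of $\cK_L$ and of $\cV_L$ have energy $eL^2$, where $e$ is the energy density of $\omega$. By the gap, unit vectors of $\cV_L$ then have negligible weight outside $\cK_L$. So $\dim\cK_L=\dim\cV_L$.
\end{proof}

\section{Locally vacuum states on surfaces}\label{sec:surfaces}

\subsection{Conventions}
From now on, states and operators come in bounded families indexed by the scale $L$, which runs through an infinite set of integers. We write $\approx$ for equality up to a negligible error, in trace norm for states and in norm otherwise. A statement valid for all families holds uniformly, as one sees by choosing the worst case for each $L$.

A vector $\Psi$ lives on a set of sites together with an arbitrary reference system, and $\Psi_X$ is its reduced density matrix. Mixed states are purified without comment. We often use Uhlmann's theorem: vectors whose marginals on $X$ are $\ep$-close become $O(\sqrt\ep)$-close after an isometry on the complement of $X$, with ancillas added if needed.

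At scale $L$ we only use sets $X\subset\Z^2$ such that $X$ or $X^c$ has diameter $O(L)$. Then $\cH=\cH_X\otimes\cH_{X^c}$, and $\omega_X=\Omega_X$ has finite rank. By purity and Kaplansky's theorem, \eqref{eq:cluster} remains true when one of the two sets is cofinite. Put $\ell=\lceil L^{1/4}\rceil$ and let $X^+$ be the $\ell$-neighbourhood of $X$. We say that $\Psi$ is \emph{vacuum on $X$} if $\Psi_X\approx\|\Psi\|^2\omega_X$.

\begin{lemma}\label{lem:test}
Let $\rho$ be a state on $XY$ with a purification $\Phi$ on $XYR$ such that $\Phi_{XR}\approx\rho_X\otimes\Phi_R$.
\begin{enumerate}
\item[(a)] There is a projection $\Pi$ on $XY$ with $\rho(\Pi)\approx1$, such that $\Psi_{XR}\approx\rho_X\otimes\Psi_R$ for every reference $R$ and every $\Psi$ in the range of $\Pi$.
\item[(b)] There is a channel from $Y$ to $XY$ that takes $\Psi_{YR}$ to $\Psi_{XYR}$, up to a negligible error, whenever $\Psi_{XY}\approx\rho$.
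\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi\in\cH_X\otimes\cH_1$ purify $\rho_X$ and let $\zeta\in\cH_2\otimes\cH_R$ purify $\Phi_R$. There is an isometry $W:\cH_Y\to\cH_1\otimes\cH_2$ with $\|W\Phi-\xi\otimes\zeta\|\le\eta$, where $\eta>0$ is negligible. Let $\Pi$ be the spectral projection of $W^*|\xi\rangle\langle\xi|W$ for $[1-\eta,1]$. Then $\rho(1-\Pi)\le\eta$, and unit vectors in the range of $\Pi$ satisfy $\|(1-|\xi\rangle\langle\xi|)W\Psi\|^2\le\eta$. This gives (a). For (b), apply $W$, discard $\cH_1$, prepare $\xi$ afresh, and apply a channel that inverts $W$ on its range. This restores $\Phi$, and hence every purification of $\rho$.
\end{proof}

By Assumption \ref{ass} the lemma applies to $\rho=\omega_{X^+}$. We denote the resulting projection by $\Pi_X$; it is supported in $X^+$. Thus
\begin{equation}\label{eq:tests}
\begin{gathered}
\Psi\text{ is vacuum on }X^+\ \Longrightarrow\ \Pi_X\Psi\approx\Psi\ \Longrightarrow\ \Psi\text{ is vacuum on }X,\\
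(1-\Pi_Y)\Pi_X\approx0\quad\text{if }Y^+\subset X.
\end{gathered}
\end{equation}
In particular, at the cost of a margin $\ell$, being vacuum on a set is preserved by linear combinations and by bounded operators supported elsewhere.

\subsection{Extension and gluing}
A \emph{surface} is a 2-manifold with an atlas whose transition maps are translations by vectors of $\Z^2$. At scale $L$ it carries the sites pulled back from $L^{-1}\Z^2$, and $\omega$ makes sense in each chart. A \emph{complex} is a finite subcomplex of the square grid of mesh $1/m$ on a surface, for some integer $m$. Surfaces, complexes and their neighbourhoods do not depend on $L$. We write $K^\ep$ for the open $\ep$-neighbourhood of $K$. Only a small neighbourhood of a complex matters, so new pieces can be attached to it abstractly. Overlapping sheets carry distinct sites.

\begin{definition}
A vector or state is \emph{locally vacuum} on an open set $U$ if every point of $U$ has a square neighbourhood on which it is vacuum. It is locally vacuum \emph{near} $K$ if this holds on some $K^\ep$.
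\end{definition}

By \eqref{eq:tests}, the vectors that are locally vacuum on $U$ form a linear space. We say that a complex $K'$ \emph{retracts} to a subcomplex $K$ if $H_*(K',K;\Z_2)=0$. The next two propositions are proved in Appendix \ref{app:ext}.

\begin{proposition}\label{prop:ext}
Let $K'$ retract to $K$, let $P$ be the closure of $K'\setminus K$, and let $\ep>0$ be small. There is a channel $\cE$, acting within $P^\ep\setminus K^{\ep/2}$ and reading only sites of $K^\ep$, with the following properties.
\begin{enumerate}
\item[(a)] If $\Psi$ is locally vacuum on $K^\ep$, then $\cE(\Psi)$ is locally vacuum on $(K')^{\ep/2}$.
\item[(b)] If $\Psi$ is locally vacuum on $P^\ep$, then $\cE(\Psi)\approx\Psi$ on $(K')^{\ep/2}\cup R$, where $R$ is everything outside $P^\ep$, including the reference.
\end{enumerate}
\end{proposition}

We summarize (a) by saying that states \emph{extend} from $K$ to $K'$, and (b) by saying that $K$ \emph{determines} $K'$. Lost margins can be regained by thickening $K'$. Taking $K$ to be a point in (b), we see that a state which is locally vacuum near a contractible complex in the plane is vacuum on it.

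A \emph{loop} is an embedded closed edge path. It is \emph{standard} if its neighbourhood is that of a loop embedded in the plane, or that of the circle $\beta=(\R/\Z)\times\{0\}$ in the cylinder $(\R/\Z)\times\R$. Let $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1^2$ be the fidelity.

\begin{proposition}\label{prop:loop}
There is a constant $p_0>0$ with the following property. Let $\gamma$ be a standard loop, let $g$ be an open segment whose closure lies inside one of its edges, and let $\ep>0$ be small.
\begin{enumerate}
\item[(a)] There is a contraction $T$ supported in $\gamma^\ep$ such that $T\Psi$ is locally vacuum on $\gamma^{\ep/4}$ for every $\Psi$, and $T\Psi\approx\Psi$ if $\Psi$ is locally vacuum on $\gamma^\ep$.
\item[(b)] There are a locally vacuum state $\tau$ on $\gamma^{\ep/4}$ and a channel $\cG$ acting in $g^\ep$, such that $\cG$ takes every locally vacuum state on $(\gamma\setminus g)^\ep$ to a state that restricts to $\tau$, up to a negligible error. For large $L$, every state $\sigma$ that is locally vacuum on $\gamma^\ep$ satisfies $F(\sigma,\tau)\ge p_0$ on $\gamma^{\ep/4}$.
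\end{enumerate}
\end{proposition}

\begin{remark}\label{rem:stable}
Both $\cE$ and $T$ are composed of a fixed number of operations. In Proposition \ref{prop:ext}(b) and in the relation $T\Psi\approx\Psi$, each operation only requires $\Psi$ to be vacuum on one set, which is a small rectangle or a subset of $(\gamma\setminus g)^\ep$. If $\Psi$ is merely within $o(1)$ of $\omega$ on each of these sets, then Uhlmann's theorem, applied to one operation at a time, gives the same conclusions up to $o(1)$.
\end{remark}

\subsection{Sectors of a loop}
A \emph{core} of an annulus is a loop in its interior to which it retracts.

\begin{proposition}\label{prop:sectors}
Let $A$ be an annulus with a standard core. There are a set $\Sigma$ with $|\Sigma|\le2/p_0$ and states $\sigma_x$, $x\in\Sigma$, locally vacuum near $A$, with the following properties.
\begin{enumerate}
\item[(a)] In any neighbourhood of any core there is a POVM $(f_x)_{x\in\Sigma}$ with $\sigma_y(f_x)\approx\delta_{xy}$.
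\item[(b)] If $\Psi$ is locally vacuum near $A$, and $R$ consists of the reference and of sites at a positive distance from $A$, then
\begin{equation}\label{eq:classical}
\Psi_{AR}\approx\sum_{x\in\Sigma}\sigma_x\otimes\mu_x
\end{equation}
for some positive operators $\mu_x$ on $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma$ be the standard core. Define a channel $\cN$ on $A$ as follows. Apply the two-outcome instrument whose first Kraus operator is $T$. On the second outcome, replace the state by $\tau$. Then extend from $\gamma$ to $A$ by Proposition \ref{prop:ext} and restrict to $A$.

Every output of $\cN$ is the restriction of a state that is locally vacuum near $A$. Moreover $\cN(\Psi_{AR})\approx\Psi_{AR}$ for $\Psi$ as in (b). Indeed, we can first extend $\Psi$ to any required margin without changing $\Psi_{AR}$, and then use Propositions \ref{prop:loop}(a) and \ref{prop:ext}(b). So $\eta=\|\cN^2-\cN\|_\diamond$ is negligible.

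Kitaev's theorem \cite[Section 12]{Kit24} states that for such a channel there are a finite dimensional $C^*$-algebra $\cB$ and unital completely positive maps $\Delta:\cB\to\cA_A$ and $\Upsilon:\cA_A\to\cB$ with
\[
\|\Delta\Upsilon-\cN^*\|_{cb}=O(\eta),\qquad\|\Upsilon\Delta-\mathrm{id}\|_{cb}=O(\eta),
\]
where the constants do not depend on the dimension. It follows that $\Upsilon\approx\Upsilon\cN^*$. Hence every state of the form $\rho\circ\Upsilon$ is negligibly close to an output of $\cN$.

Let $\gamma'$ be any core and let $\cE'$ be the extension channel from a given neighbourhood of $\gamma'$ to $A$. The map $\Delta'=(\cE')^*\Delta$ takes values in that neighbourhood, and $\Upsilon\Delta'\approx\mathrm{id}$ by Proposition \ref{prop:ext}(b). For a contraction $b\in\cB$ the Schwarz inequality gives
\[
b^*b\approx\Upsilon(\Delta'b)^*\Upsilon(\Delta'b)\le\Upsilon\big((\Delta'b)^*\Delta'b\big)\le\Upsilon\Delta'(b^*b)\approx b^*b.
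\]
Near equality in the first inequality implies $\Upsilon(O\,\Delta'b)\approx\Upsilon(O)\,b$ for all contractions $O$. If $\Delta'$ and $\Delta''$ belong to disjoint cores, we obtain
\[
b_1b_2\approx\Upsilon(\Delta'b_1\,\Delta''b_2)=\Upsilon(\Delta''b_2\,\Delta'b_1)\approx b_2b_1.
\]
So $\cB=\C^\Sigma$ is commutative for large $L$. Let $\sigma_x$ be locally vacuum approximants of the components of $\Upsilon$, and let $f_x$ be the images of the minimal projections under $\Delta'$. Then (a) holds, and (b) follows from $\cN^*\approx\Delta\Upsilon$. Finally, take the $f_x$ in $\gamma^{\ep/4}$. Proposition \ref{prop:loop}(b) gives $\tau(f_x)\ge p_0/2$ for every $x$, so $|\Sigma|\le2/p_0$.
\end{proof}

We say that $\Psi$ \emph{has sector $x$} on a core if $f_x\Psi\approx\Psi$.

\begin{lemma}\label{lem:sew}
Let $\Psi$ be locally vacuum on an open set $U\supset A$.
\begin{enumerate}
\item[(a)] The vectors $f_x\Psi$ are locally vacuum on $U$. Up to negligible errors they do not depend on the choice of core, and $f_yf_x\Psi\approx\delta_{xy}f_x\Psi$.
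\item[(b)] If $\Psi$ is a unit vector in which neighbourhoods of two disjoint cores are uncorrelated, up to a negligible error, then $\Psi$ has a definite sector.
\item[(c)] Remove from $A$ a thin band around a core. For each $x$, a channel acting on the two adjacent collars restores the band in every $\Psi$ of sector $x$. The same channel \emph{sews} any state that is locally vacuum near the remainder, and has sector $x$ on both sides, into a locally vacuum state.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:classical}, $(f_x\Psi)_{AR}\approx\sigma_x\otimes\mu_x$. So $f_x\Psi$ is locally vacuum inside $A$, and by \eqref{eq:tests} also away from the support of $f_x$. The other relations in (a) hold in each $\sigma_y$, hence in $\Psi$. In (b), the probability $p$ of each sector satisfies $p\approx p^2$.

For (c), apply \eqref{eq:classical} to sub-annuli. In sector $x$ the band is uncorrelated with everything beyond the collars, so Lemma \ref{lem:test}(b) provides the channel. In the same way, two collars that both have sector $x$ are uncorrelated with each other. Their joint state is therefore the same as in $\sigma_x$. Applying this to collars wider than those on which the channel acts shows that the output is locally vacuum.
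\end{proof}

By Proposition \ref{prop:ext}, annuli with a common core have the same sectors. So each core $\gamma$ has a set of sectors $\Sigma(\gamma)$, and an annulus identifies those of its cores. We write $\Sigma_{\rm pl}$ for the sectors of planar loops around the origin. By Lemma \ref{lem:sew}(b), $\omega$ has a definite sector on every planar loop, which we call $1$. If a locally vacuum state has sector $1$ on a planar loop, and nothing is attached on the inner side, then the loop can be \emph{filled} with a disc by Lemma \ref{lem:test}(b).

\section{Planar loops and superselection sectors}\label{sec:dhr}

\begin{proposition}\label{prop:dhr}
For all large $L$ we have $|\Sigma_{\rm pl}|=N$. In particular $N$ is finite.
\end{proposition}

\subsection{Extension to infinity}
Fix a large $L$. In lattice units, let
\[
A_j=2^jL\,\big([-2,2]^2\setminus(-1,1)^2\big),\qquad E_k=\bigcup_{j\ge k}A_j.
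\]
Section \ref{sec:surfaces} applies to $A_j$ at scale $2^jL$, with errors $\eta_j$ whose tails $\sum_{i\ge j}\eta_i$ are negligible at that scale. By Lemma \ref{lem:sew}(b), a sector at one scale is a definite sector at the next, and conversely. We can therefore use the same set $\Sigma_{\rm pl}$ for all $j$.

A \emph{corridor} is a union of sets $G_j=2^jG_0$, where $G_0$ is a thin neighbourhood in $A_0$ of a simple grid path from a point $u$ of the inner boundary to the point $2u$. Every cone contains a corridor, apart from a bounded set. The closure $V_j$ of $A_j\setminus G_j$ is a disc. We use two sequences of extensions:
\begin{itemize}
\item[(I)] starting from $V_k$ or from $A_k$, attach $V_{k+1},V_{k+2},\dots$;
\item[(II)] starting from $A_k\cup\bigcup_{j>k}V_j$, attach $G_{k+1},G_{k+2},\dots$.
\end{itemize}
Each step attaches a disc along an arc, and after the first step each is a rescaled copy of the one before. We perform the steps with Proposition \ref{prop:ext}, thickening the outer edge of each new piece to provide the margin for the next. By part (b), each sequence reproduces, jointly with the reference, any state that is locally vacuum near the attached pieces at their own scales. The error is at most $\sum_{j\ge k}\eta_j$, whatever the number of steps.

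Call a state $\varphi$ on $\cA$ \emph{asymptotically vacuum} if, for every cone $\Lambda$, the restriction of $\varphi-\omega$ to $\Lambda^c\cap E_k$ tends to zero in norm as $k\to\infty$.

\begin{lemma}\label{lem:tail}
There are states $\rho_{a,k}$ on $\cA_{E_k}$, $a\in\Sigma_{\rm pl}$, with the following property. Let $\varphi$ be asymptotically vacuum, with GNS triple $(\pi,\cH_\varphi,\Phi)$. Put $\cM=\pi(\cA)''$ and $\psi(O\otimes b)=\langle\Phi,\pi(O)b\Phi\rangle$ for $b\in\cM'$. Then
\[
\Big\|\psi|_{\cA_{E_k}\otimes\cM'}-\sum_a\rho_{a,k}\otimes\mu_{a,k}\Big\|\longrightarrow0\qquad(k\to\infty)
\]
for positive functionals $\mu_{a,k}$ on $\cM'$. Up to $o(1)$, $\mu_{a,k}(1)$ is the probability of sector $a$ on $A_k$.
\end{lemma}

\begin{proof}
Take a straight corridor. Starting from a thickening $\hat A_k$ of $A_k$, perform (I) with a slightly narrower corridor, and then (II). Let $\rho_{a,k}$ be the image of $\sigma_a$.

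Each of the two sequences requires the vacuum property only on a subset of the complement of a cone, and there $\varphi$ is within $o(1)$ of $\omega$. By Uhlmann's theorem, $\Phi$ is within $o(1)$ of a vector that is exactly $\omega$ on any given finite part of that subset, uniformly in the part. So the two sequences reproduce $\psi$ on $E_k$ from its restriction to $\hat A_k$, up to $o(1)$.

By Remark \ref{rem:stable}, with a square loop as core, that restriction is fixed up to $o(1)$ by the channel $\cN$ of $\hat A_k$. It therefore has the form \eqref{eq:classical} up to $o(1)$.
\end{proof}

\begin{lemma}\label{lem:charged}
For each $a\in\Sigma_{\rm pl}$ there is an asymptotically vacuum state $\varphi_a$ in which the probability of sector $a$ on $A_k$ tends to one.
\end{lemma}

\begin{proof}
Start with $\sigma_a$ near $A_J$ and extend inwards, one shell at a time. Put any state on the sites inside $A_0$. By Proposition \ref{prop:ext}(b), the result is within $\sum_{i\ge j}\eta_i$ of $\sigma_a$ on $A_j\cup A_{j+1}$, for every $j<J$. Let $\varphi_a$ be a weak-$*$ limit point as $J\to\infty$. It is locally vacuum near each $A_j$ at its own scale, with sector $a$.

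Given a cone $\Lambda$, choose a corridor in it. The state $\varphi_a$ is vacuum near the disc $V_k$, and sequence (I) reproduces both $\varphi_a$ and $\omega$ on $\bigcup_{j\ge k}V_j$ from there. For large $k$ this set contains $\Lambda^c\cap E_k$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dhr}}
We use that two factor states of a spin system are quasi-equivalent if and only if their difference tends to zero in norm outside large finite sets \cite[Corollary 2.6.11]{BR}.

\subsubsection{Upper bound}
Take $n$ distinct superselection sectors and a vector state $\varphi_i$ in each. By the criterion just quoted, the $\varphi_i$ are asymptotically vacuum. The central projections of the direct sum of the $n$ representations lie in the weak closure of $\cA_{E_k}$. So for each $k$ there are contractions $O_j\in\cA_{E_k}$ with $\varphi_i(O_j)$ arbitrarily close to $\delta_{ij}$. By Lemma \ref{lem:tail}, the matrix $\varphi_i(O_j)$ is within $o(1)$ of a matrix of rank at most $|\Sigma_{\rm pl}|$. Hence $n\le|\Sigma_{\rm pl}|$.

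\subsubsection{Lower bound}
Apply Lemma \ref{lem:tail} to $\varphi_a$. Only one term of the sum survives. So on $\cA_{E_k}\otimes\cM'$ the state $\psi$ is within $o(1)$ of the product $\varphi_a\otimes\mu$ of its marginals.

A central projection of $\cM$ lies both in $\pi(\cA_{E_k})''$ and in $\cM'$, so its expectation $p$ satisfies $p=p^2$. As $\Phi$ is separating for $\cM'$, the algebra $\cM$ is a factor. Then $\psi$ is a pure state of $\cA\otimes\cM'$, while $\varphi_a\otimes\mu$ generates the factor $\cM\bar\otimes\cM'$. These two states are close on the commutant of a full matrix algebra, so they are quasi-equivalent. It follows that $\cM$ is of type I, and $\pi$ is a multiple of an irreducible representation $\pi_a$. The sector measurements on $A_k$ show that different labels give inequivalent representations.

Let $\Lambda$ be a cone. The factor representations $\pi_a|_{\cA_{\Lambda^c}}$ and $\pi_1|_{\cA_{\Lambda^c}}$ are quasi-equivalent, because $\varphi_a$ is asymptotically vacuum. Their commutants contain the factors $\pi_a(\cA_\Lambda)''$ and $\pi_1(\cA_\Lambda)''$. If either factor were finite, the corresponding state would approach the trace far out in $\Lambda$. But it approaches $\omega$ there, so translation invariance would make the pure state $\omega$ tracial. Both commutants are therefore properly infinite. As the Hilbert spaces are separable, the two restrictions are unitarily equivalent \cite[Section V.3]{Tak}. So each $\pi_a$ defines a superselection sector, and $N\ge|\Sigma_{\rm pl}|$. \qed

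\section{The torus}\label{sec:torus}

\subsection{Translations}
Take a planar annulus around the origin whose width and inner radius are much larger than one. If we shift $\sigma_a$ horizontally by $n$ sites, with $|n|\le L$, the result has a definite sector on the middle part of the annulus, by Lemma \ref{lem:sew}(b). The case $n=1$ defines a permutation $t$ of $\Sigma_{\rm pl}$. The errors are uniform in $n$, so for large $L$ induction shows that the shift by $n$ sites has sector $t^n(a)$. In the same way, vertical shifts on the cylinder define a permutation $s$ of $\Sigma(\beta)$.

\begin{proposition}\label{prop:count}
For large $L$ we have $|\Sigma(\beta)|\le N$, with equality if $t^L$ is the identity.
\end{proposition}

To prove this we exhibit the sectors of a planar loop and those of $\beta$ as two families of minimal projections in one algebra.

\subsection{A handle with a planar and a straight cycle}
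In this subsection lengths are measured in units of $1/10$, so that $v=(10,0)$ is a translation by $L$ sites. Take the ring $[-4,4]^2\setminus(-2,2)^2$ with the band $B=[4,12]\times[-1,1]$ attached on its right. Glue the right end of $B$ to the segment $\{2\}\times[-1,1]$ of the inner boundary of the ring, by the translation $-v$.

The result is a punctured torus $X$. It contains the planar loop $\alpha=\partial[-3,3]^2$ and the straight loop $\beta=[3,13]\times\{0\}$, which cross once. Let $c=\partial X$. We need a notion of trivial sector on $c$.

Let $\alpha_{\rm out}=\partial[-4,4]^2$. Let $\alpha_{\rm in}$ be the inner boundary of the ring, which in the chart of the band is $\partial([8,12]\times[-2,2])$. Its left side crosses the band on a different sheet. The complex
\[
Y=\alpha_{\rm out}\cup B\cup\alpha_{\rm in}
\]
contains $c$. Along the top, left and bottom sides of $\alpha_{\rm in}$ we attach, on a new sheet, the disc
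\[
D=\big([-5,12]\times[-5,5]\big)\setminus\big((8,12]\times(-2,2)\big).
\]
Pushing these three sides across $D$ turns $\alpha_{\rm in}$ into $\alpha_{\rm big}=\partial([-5,12]\times[-5,5])$. It turns $Y$ into
\[
Y'=\alpha_{\rm out}\cup B\cup\alpha_{\rm big},
\]
and $c$ into a loop $c'\subset Y'$. The complex $Y\cup D$ retracts to both $Y$ and $Y'$.

Unlike $Y$, the complex $Y'$ embeds in the plane. There $c'$ bounds the disc $D'$, the closure of what remains of $[-5,12]\times[-5,5]$ after removing $[-4,4]^2\cup B$. A thickening of $c\cup D$ is an annulus with cores $c$ and $c'$. We define the sector $1$ on $c$ to be the one that corresponds to the sector $1$ on the planar loop $c'$.

\begin{lemma}\label{lem:handle}
The following hold for states that are locally vacuum near $X$.
\begin{enumerate}
\item[(a)] Two states with sector $1$ on $c$ agree on $X$, up to a negligible error, if they have the same definite sector on $\alpha$, or the same definite sector on $\beta$.
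\item[(b)] A state with sector $1$ on $\alpha$ has sector $1$ on $c$.
\item[(c)] If $t^L(a)=a$, there is a state with sector $a$ on $\alpha$ and sector $1$ on $c$.
\item[(d)] For every $x\in\Sigma(\beta)$ there is a state with sector $x$ on $\beta$ in which the sector $1$ on $\alpha$ has probability at least $p_0/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\gamma$ be $\alpha$ or $\beta$. Removing a thin band around $\gamma$ from $X$ leaves a pair of pants $X_\gamma$, bounded by $c$ and two parallel copies of $\gamma$. Let $K$ consist of one of these copies and a path from it to the point $(-4,0)\in c$ that meets $c$ nowhere else. Then $X_\gamma$ retracts to $K\cup c$. The sector on $\gamma$ fixes the state near $K$, by Propositions \ref{prop:sectors} and \ref{prop:ext}(b).

We claim that, for states with sector $1$ on $c$, the complex $K$ determines $K\cup c$. Extend the state from $K\cup c$ to $K\cup c\cup D$. This complex retracts to $K\cup c'$, so $K\cup c'$ determines the extension. The extension has sector $1$ on $c'$, and $K$ meets $c'$ from the side opposite to $D'$. We can therefore restrict to a neighbourhood of $K\cup c'$ and fill in $D'$, without changing the state on a smaller neighbourhood. Finally $K\cup D'$ retracts to $K$, so $K$ determines the filled state. This proves the claim.

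The state is thus fixed near $X_\gamma$. The band is recovered by Lemma \ref{lem:sew}(c).

(b) The state is vacuum near $\alpha_{\rm out}$ and near $\alpha_{\rm in}$. Extend it from $Y$ to $Y\cup D$. Since $\alpha_{\rm in}\cup D$ is planar, the extension has sector $1$ on $\alpha_{\rm big}$. Restrict to $Y'$ and fill $\alpha_{\rm out}$. A thickening of the resulting complex is a planar annulus with cores $\alpha_{\rm big}$ and $c'$. So the sector on $c'$, and hence on $c$, is $1$.

(c) Take $\sigma_a$ on a large planar annulus with inner boundary $\alpha_{\rm out}$. It is vacuum near the disc $D'$, so it has sector $1$ on $c'$. Restrict it to $Y'$, extend to $Y\cup D$, restrict to $Y$, and extend to $X_\alpha$. The result has sector $1$ on $c$ and sector $a$ on $\alpha_{\rm out}$. On $\alpha_{\rm in}$ it has the sector transported from $\alpha_{\rm big}$. The charts of the ring and of the band differ there by $v$, so in the chart of the ring this sector is $t^{-L}(a)=a$. We can now sew along $\alpha$.

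(d) Extend $\sigma_x$ from $\beta$ to $\beta\cup(\alpha\setminus g)$, where $g$ is a segment on the left side of $\alpha$. Close $\alpha$ with the channel $\cG$ of Proposition \ref{prop:loop}(b), and extend from $\alpha\cup\beta$ to $X$. The sector on $\beta$ is still $x$. The state near $\alpha$ is $\tau$, and $F(\omega,\tau)\ge p_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
It suffices to prove the claim along any infinite set of scales on which $|\Sigma(\beta)|$ is constant. We identify the sets of sectors at these scales with fixed sets. Consider the bounded families of vectors that are locally vacuum on a fixed neighbourhood of $X$, with reference space $\ell^2$, and have sector $1$ on $c$. Let $\cF$ be the Hilbert space obtained from them by taking the limit of inner products along a free ultrafilter.

Let $(e_a)$ and $(f_x)$ be the sector measurements near $\alpha$ and $\beta$. They commute with the sector measurement near $c$, having disjoint supports. By Lemma \ref{lem:sew}(a) they define two resolutions of the identity on $\cF$ by orthogonal projections. Let $\cC$ be the $*$-algebra they generate. Its elements are represented by operators supported in $X$. So Lemma \ref{lem:handle}(a) and polarization give
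\[
e_a\,\cC\,e_a=\C e_a,\qquad f_x\,\cC\,f_x=\C f_x.
\]
Hence $\cC$ is a finite dimensional $C^*$-algebra in which every nonzero $e_a$ and every nonzero $f_x$ is minimal. All decompositions of its identity into minimal projections have the same length. The number of nonzero $e_a$ therefore equals the number of nonzero $f_x$.

Every $f_x$ is nonzero. Indeed, let $\Psi$ purify the state of Lemma \ref{lem:handle}(d). Then $e_1\Psi$ belongs to $\cF$ by part (b), and
\[
\|f_xe_1\Psi\|\ge|\langle f_x\Psi,e_1\Psi\rangle|\ge p_0/2-o(1).
\]
Thus $|\Sigma(\beta)|\le|\Sigma_{\rm pl}|=N$. If $t^L$ is the identity, every $e_a$ is nonzero by part (c), and equality holds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The surface $\T=\R^2/\Z^2$ carries the sites $\T_L$. Removing a thin horizontal band leaves an annulus with sectors $\Sigma(\beta)$. In a chart around the band, the state $\sigma_x$ has sector $x$ on the upper collar and $s^{-L}(x)$ on the lower collar. If $s^L(x)=x$, sewing gives a locally vacuum state $\rho_x$ on $\T$.

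Conversely, let $\Psi$ be a unit vector with a reference $R$ that is locally vacuum on $\T$ and has sector $x$. The two collars lie in a common annulus around the band, so $s^L(x)=x$. By \eqref{eq:classical} and Lemma \ref{lem:sew}(c),
\begin{equation}\label{eq:pure}
\Psi_{\T R}\approx\rho_x\otimes\Psi_R.
\end{equation}
Applied to a purification of $\rho_x$, this shows that $\rho_x\approx|\psi_x\rangle\langle\psi_x|$ for a unit vector $\psi_x$. These vectors have different sectors, so they are orthogonal up to negligible errors. Define
\[
\cV_L=\operatorname{span}\{\psi_x:\ x\in\Sigma(\beta),\ s^L(x)=x\}.
\]

Vectors of $\cV_L$ are locally vacuum. They are therefore vacuum on squares of side $3/4$, and finitely many such squares contain all squares of side $1/2$. This proves (1).

If $\Psi$ is as in (2), it is locally vacuum, and so is each term of $\Psi=\sum_xf_x\Psi$. A term whose norm is not negligible can be normalized along a subsequence, which forces $s^L(x)=x$ there. By \eqref{eq:pure}, each term with $s^L(x)=x$ is negligibly close to a multiple of $\psi_x$. This proves (2).

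Finally, $\dim\cV_L\le|\Sigma(\beta)|\le N$ by Proposition \ref{prop:count}. Both $t$ and $s$ permute at most $N$ elements. If $N!$ divides $L$, then $t^L$ and $s^L$ are the identity, and both inequalities are equalities. \qed

\appendix

\section{Entropy estimates}\label{app:entropy}

In the appendices we use lattice units unless stated otherwise. The entropy $S$ and the (conditional) mutual information $I$ refer to $\omega$ unless a vector is indicated, and complements include the purifying system.

\subsection{Sets that touch at isolated points}
Fix a large absolute constant $M$. Two disjoint sets $X,Y$, at least one of them finite, are \emph{separated} if for every $r\ge1$ there are at most $Mr^M$ pairs in $X\times Y$ at distance at most $r$. If one set has diameter $O(L)$, this is automatic for $r\ge\ell$ and large $L$.

\begin{lemma}\label{lem:sep}
The mutual information $I(X:Y)$ is bounded uniformly over separated pairs.
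\end{lemma}

\begin{proof}
By lower semicontinuity we may take both sets finite. Let $X_k$ consist of the sites of $X$ whose distance to $Y$ lies in $[2^k,2^{k+1})$. Then $|X_k|\le M2^{(k+1)M}$. By \eqref{eq:cluster}, the state on $X_{\ge k}Y$ is within $\ep_k$ of a product, where $\ep_k=O(2^{-pk})$ for all $p$. The Alicki--Fannes inequality \cite{Win} gives $I(X_k:Y|X_{>k})=O(\ep_k|X_k|+\sqrt{\ep_k})$. Now sum over $k$ using the chain rule.
\end{proof}

A triple $(A,B,C)$ of disjoint sets is a \emph{cut} if it has the following form. The set $B$ consists of one or two rectangles with sides between $L^{1/2}$ and $O(L)$. Each rectangle is halved by a segment parallel to a side, its \emph{seam}. Let $P_0$ be $A$ together with one half of each rectangle, and let $Q_0$ be $C$ together with the other halves. We require that a site of $P_0$ and a site of $Q_0$ are within distance $\ell$ only if they lie in the same rectangle.

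\begin{lemma}\label{lem:cut}
There is a constant $\kappa$ such that, for large $L$, $I_\Psi(A:C|B)\le\kappa$ for every cut and every unit vector $\Psi$ that equals $\omega$ on $(AB)^+$ or on $(BC)^+$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of sites of $B$ that are closer to a seam than to $B^c$. Put $P=P_0\setminus Z$ and $Q=Q_0\setminus Z$. For $Y\supset Z$ we have $S(Y)=S(Y\setminus Z)-S(Z)+I(Z:Y^c)$ in any pure state. Using this for $Y=AB,BC,B,ABC$, together with monotonicity of mutual information, we find
\[
I_\Psi(A:C|B)\le I_\Psi(A:C|B\setminus Z)+I_\Psi(Z:B^c)\le I_\Psi(P:Q)+I_\Psi(Z:B^c).
\]
Suppose that $\Psi$ equals $\omega$ on $(AB)^+$; the other case is symmetric. Put $W=(AB)^+\setminus Q$, so that $I_\Psi(P:Q)\le I_\Psi(P:W^c)$. The quantities $I_\Psi(P:W^c)$ and $I_\Psi(Z:B^c)$ depend only on $\Psi_W$ and $\Psi_B$. They can therefore be evaluated in $\omega$.

For $r<\ell$, a pair at distance at most $r$ in $Z\times B^c$ or in $P\times W^c$ lies within $O(r)$ of an endpoint of a seam. So both pairs of sets are separated, and Lemma \ref{lem:sep} applies.
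\end{proof}

The proof also applies on a surface, provided that the set on which $\Psi$ equals $\omega$ lies in a chart.

\subsection{The entropy of a rectangle}
Let $S(m,n)$ be the entropy of an $m\times n$ rectangle.

\begin{lemma}\label{lem:rect}
There are constants $a,b,g$ such that $S(m,n)=am+bn+g+o(1)$ as $m,n\to\infty$ with $\max(m,n)\le\min(m,n)^{3/2}$.
\end{lemma}

\begin{proof}
Let $X$ be an $m\times n$ rectangle with $\max(m,n)\le\min(m,n)^2$. Divide its boundary into at most five straight segments $e_i$. Let $T_i$ be the lens of sites $x$ with
\[
\operatorname{dist}(x,e_i)<\tfrac1{10}\min\big(\operatorname{dist}(x,\partial e_i),\,w_i\big),
\]
where the cutoffs satisfy $\max(m,n)^{1/2}\le w_i\le\min(m,n)$. Write $T_i^{\rm in}$ and $T_i^{\rm out}$ for its parts inside and outside $X$, and $T^{\rm in}$, $T^{\rm out}$ for the unions over $i$.

In a pure state on $UVW$ one has $I(U:W|V)=I(U:W)$. Two applications of the chain rule therefore give
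\[
0\le I(X:X^c)-I(T^{\rm in}:T^{\rm out})\le I(X\setminus T^{\rm in}:X^c)+I(X:X^c\setminus T^{\rm out}).
\]
Both pairs on the right are separated, and each lens is separated from the union of the others. Lemma \ref{lem:sep} yields
\begin{equation}\label{eq:lenses}
2S(X)=\sum_iI(T_i^{\rm in}:T_i^{\rm out})+O(1).
\end{equation}

Apply \eqref{eq:lenses} to an $m\times m$ square. Varying the cutoff shows that the term $J(m)$ of a horizontal segment of length $m$ does not depend on the cutoff, up to $O(1)$. Subdividing the top side shows that $J(m_1+m_2)=J(m_1)+J(m_2)+O(1)$. By Fekete's lemma, $J(m)=am+O(1)$. The same holds for vertical segments, with a constant $b$. Hence $G(m,n)=S(m,n)-am-bn$ is bounded for $\max(m,n)\le\min(m,n)^2$.

By strong subadditivity and translation invariance, $G$ is concave in each variable. Comparing with $G(n^2,n)$, we get
\[
G(m',n)\ge G(m,n)-O\big((m'-m)/n^2\big)\qquad\text{for }\sqrt n\le m\le m'\le n^2/2,
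\]
and likewise in the second variable. In particular $G(n',n')\ge G(n,n)-O(1/n)$ for $n\le n'\le2n$, and by iteration for all $n'\ge n$. So the bounded sequence $G(n,n)$ converges to some $g$. For $n\le m\le n^{3/2}$ the same inequalities place $G(m,n)$ and $G(n,m)$ between $G(n,n)-o(1)$ and $G(m,m)+o(1)$.
\end{proof}

\section{Construction of the extension channels}\label{app:ext}

We use the universal recovery theorem \cite{JRSWW}. It states that for every state $\rho_{BC}$ there is a channel $\cR$ from $B$ to $BC$ such that every extension $\rho_{ABC}$ satisfies
\begin{equation}\label{eq:rec}
F\big(\rho_{ABC},\cR(\rho_{AB})\big)\ge e^{-I_\rho(A:C|B)}.
\end{equation}
To \emph{shrink} a set by $r$ means to delete its sites within distance $r$ of the complement. We put $k=\lceil\log^2L\rceil$, so that $k\ell=o(L)$ and any exponential decay in $k$ is negligible. All lengths in the statements of Lemmas \ref{lem:unique}--\ref{lem:finger} are proportional to $L$, up to $o(L)$.

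\subsection{A contraction estimate}

\begin{lemma}\label{lem:contract}
There are $\delta,\lambda>0$ such that the following holds for large $L$. If $(A,B,C)$ is a cut in the plane with $I(A:C|B)\le\delta$, and if $X\supset(AB)^+$, $Y\supset BC$ and $Z^+\subset ABC$, then
\[
\|(1-\Pi_Z)\Pi_Y\Pi_X\|\le1-\lambda.
\]
\end{lemma}

\begin{proof}
Suppose that a unit vector $\Psi$ in the range of $\Pi_X$ violates the bound. Then $\|(1-\Pi_Y)\Psi\|$ and $\|\Pi_Z\Psi\|$ are $O(\sqrt\lambda)$. After a negligible change, $\Psi$ equals $\omega$ exactly on $X$. Let $\cR$ be the recovery channel from $B$ to $AB$ for $\omega_{AB}$. By Lemma \ref{lem:cut} and \eqref{eq:rec},
\[
F\big(\Psi_{ABC},\cR(\Psi_{BC})\big)\ge e^{-\kappa},\qquad F\big(\omega_{ABC},\cR(\omega_{BC})\big)\ge e^{-\delta}.
\]
Since $\Psi_{BC}$ is within $O(\sqrt\lambda)$ of $\omega_{BC}$, the state $\cR(\Psi_{BC})$ is within $O(\sqrt\lambda+\sqrt\delta)$ of $\omega_{ABC}$. It gives $\Pi_Z$ an expectation close to one, whereas $\Psi$ gives it one close to zero. So the first fidelity is $O(\sqrt\lambda+\sqrt\delta)$. This is a contradiction for small $\delta$ and $\lambda$.
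\end{proof}

\subsection{Uniqueness}
In the next lemma $X$ may be cofinite. The lemma excludes, for instance, an anyon pinned in $Y$ whose partner is at infinity.

\begin{lemma}\label{lem:unique}
Let $Y=[0,u]\times[-w,w]$. Suppose that $X$ meets $[0,u+r]\times[-w-r,w+r]$ exactly in $[0,u_0]\times[-w,w]$, where $0<r\le u_0<u$. If $\Psi$ is vacuum on $X$ and on $Y$, then it is vacuum on $X\cup Y$ shrunk by $o(L)$.
\end{lemma}

\begin{proof}
Fix an integer $n\ge\kappa/\delta$, and put $\varrho=r/4$ and $h=\lfloor\varrho/n\rfloor$. For $w/2\le w'\le w$ and $0\le j<n$, let
\begin{gather*}
Q=[-\varrho,2\varrho]\times[-w'-\varrho,w'+\varrho],\\
B_j=[-\varrho,jh)\times[-w',w'],\qquad C_j=[jh,jh+h)\times[-w',w'].
\end{gather*}
By the chain rule and Lemma \ref{lem:cut},
\[
\sum_jI(Q^c:C_j|B_j)=I(Q^c:C_0\cdots C_{n-1}|B_0)\le\kappa.
\]
So one term is at most $\delta$. Let $X'$ be $X$ shrunk by $o(L)$. Translate that term so that $B_j$ becomes the tip of the part of $X'$ in $Y$. We obtain a cut $(A,B,C)$ with $AB=X'$ and $I(A:C|B)\le\delta$, where $C$ is the slab of length $h$ in front of the tip.

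Assume first that $u\le u_0+h$, and shorten $C$ to length $u-u_0$. For $1\le i\le k$, let $X_i$ and $Y_i$ be $X$ and $Y$ shrunk by $4i\ell$. Take the cut above with $AB$ equal to $X_i$ shrunk by $\ell$, and let $Z_i$ be $ABC$ shrunk by $\ell$. Then Lemma \ref{lem:contract} applies to $(X_i,Y_i,Z_i)$, and
\[
X_{i+1}^+\subset X_i\cap Z_i,\qquad Y_{i+1}^+\subset Y_i\cap Z_i,\qquad Z_{i+1}^+\subset Z_i.
\]
Put $\Psi_1=\Psi$ and $\Psi_{i+1}=(1-\Pi_{Z_i})\Psi_i$. By \eqref{eq:tests}, the norms $\|(1-\Pi_{X_i})\Psi_i\|$ and $\|(1-\Pi_{Y_i})\Psi_i\|$ start out negligible and grow by a uniformly negligible amount at each step. Hence $\|\Psi_{i+1}\|\le(1-\lambda)\|\Psi_i\|$ up to a negligible error, and $\Psi_k\approx0$. So $\Psi\approx\sum_{i<k}\Pi_{Z_i}\Psi_i$, which is vacuum on $Z_k$ by \eqref{eq:tests}.

Since $h$ is proportional to $L$, the general case follows by repeating this a bounded number of times.
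\end{proof}

It follows that a state which is locally vacuum near a rectangle is vacuum on it. To see this, first merge small squares into horizontal strips, and then merge the strips.

\subsection{Gluing two blocks}

\begin{lemma}\label{lem:glue}
Let $Q_1\subset Q_2\subset Q_3\subset Q_4$ be rectangles with the same vertical extent, each extending beyond the previous one on both sides.
\begin{enumerate}
\item[(a)] There is a contraction $T_0$ supported in $Q_3$ such that $T_0\Psi\approx\Psi$ if $\Psi$ is vacuum on $Q_3$. If $\Psi$ is vacuum on $Q_4\setminus Q_2$, then $T_0\Psi$ is vacuum on $Q_4$ shrunk by $o(L)$.
\item[(b)] Let $V$ be a Stinespring isometry of the recovery channel for $\omega$ from $Q_2\setminus Q_1$ to $Q_2$. There are an isometry $U$ with input $(Q_3\setminus Q_1)^+$ and a number $p=1-o(1)$ such that
\[
U\Psi\approx p^{-1/2}\,T_0V\Psi=V\Psi+o(1)
\]
whenever $\Psi$ is vacuum on $(Q_4\setminus Q_1)^+$. In particular, $U\Psi$ is vacuum on $Q_4$ shrunk by $o(L)$.
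\end{enumerate}
\end{lemma}

In (b) the sites of $Q_1$ are newly created, and any old copies of them become ancillas.

\begin{proof}
(a) Choose rectangles $Q_2=G_1\subset\dots\subset G_{k}=Q_3$ by lengthening both ends in equal steps. Let $X_i$ be $Q_4$ shrunk by $4i\ell$, with $G_i^+$ removed. Let $ABC$ be $Q_4$ shrunk by $(4i+1)\ell$, divided into five columns as follows. The set $AB$ is $X_i$ shrunk by $\ell$, and $Y_i=BC$ is the middle part that stops $2\ell$ short of the ends of $G_{i+1}$. Let $Z_i$ be $ABC$ shrunk by $\ell$.

The triple $(A,B,C)$ is a cut, and the two rectangles of $B$ have width of order $L/k$. By \eqref{eq:cluster} and Fannes' inequality, the entropies of the left and right parts of $AB$ add up to a negligible error, and so do those of $B$. Lemma \ref{lem:rect} then gives $I(A:C|B)=o(1)$, uniformly in $i$. So Lemma \ref{lem:contract} applies to $(X_i,Y_i,Z_i)$. Moreover,
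\[
X_{i+1}^+\subset(X_i\cap Z_i)\setminus Y_i^+,\qquad Y_j^+\cup Z_j^+\subset Z_i\quad(j>i).
\]

Define $T_0=\Pi_{Y_{k-1}}\cdots\Pi_{Y_1}$. The first claim follows from \eqref{eq:tests}. For the second, put $\Psi_1=\Psi$ and $\Psi_{i+1}=(1-\Pi_{Z_i})\Pi_{Y_i}\Psi_i$. The projections $\Pi_{X_{i+1}}$ and $\Pi_{Y_i}$ commute. So, as before, $\|(1-\Pi_{X_i})\Psi_i\|$ stays negligible and $\Psi_k\approx0$. Since $\Pi_{Y_j}\Pi_{Z_i}\approx\Pi_{Z_i}$ for $j>i$, telescoping gives
\[
T_0\Psi\approx\sum_{i<k}\Pi_{Z_i}\Pi_{Y_i}\Psi_i,
\]
which is vacuum on $Q_4$ shrunk by $O(k\ell)$.

(b) By Lemma \ref{lem:rect} and \eqref{eq:rec}, $V\Psi$ is within $o(1)$ of $\omega$ on $Q_4$. Hence $T_0V\Psi=V\Psi+o(1)$. Also $V\Psi$ is vacuum on $Q_4\setminus Q_2$, so (a) applies to it.

The operator $T_0V$ reads only $Q_3\setminus Q_1$, which is uncorrelated with the complement $R$ of $(Q_3\setminus Q_1)^+$ up to a negligible error. So $(T_0V\Psi)_R\approx p\,\Psi_R$ with $p=\omega(V^*T_0^*T_0V)$. Uhlmann's theorem provides $U$ for one purification of $\omega$ on $(Q_3\setminus Q_1)^+$, and the same $U$ then works for all purifications.
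\end{proof}

\subsection{Moving a boundary}
A \emph{finger} in a rectangle $Q$ is a sub-rectangle attached to a distinguished side of $Q$ and at a positive distance from the other three. A finger $F'$ is \emph{thinner} than $F$ if its base lies in the interior of the base of $F$. The lengths of the two fingers are unrelated. As in \cite{KKR}, we allow a margin to be discarded, which is what makes the next lemma hold in spite of spurious entropy along boundaries \cite{ZH}.

\begin{lemma}\label{lem:finger}
Let $F'$ be thinner than $F$. Up to negligible errors, a channel from $F$ to $F'$ takes $\omega_{Q^c\cup F}$ to $\omega_{Q^c\cup F'}$, and a channel from $Q\setminus F'$ to $Q\setminus F$ takes $\omega_{(F')^c}$ to $\omega_{F^c}$.
\end{lemma}

\begin{proof}
Let the fingers point to the right. Choose rectangles as in Lemma \ref{lem:glue}, with vertical extent strictly between those of $F'$ and $F$. Place $Q_3$ in the interior of $F$, and $Q_4$ in the interior of $Q$, reaching beyond the tip of $F'$. Apply $U$ with the left block taken from $\Omega$ and the right block taken from an independent copy of $\omega$. By \eqref{eq:cluster} this input is vacuum on the two blocks jointly. The whole operation is an isometry $W$ with input $F$, and $W\Omega$ is vacuum on a slightly shrunk copy $Y$ of $Q_4$.

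Let $Q_0$ be a rectangle in the interior of $Q$ in which $Y$ is a finger. Let $X$ consist of $Q_0^c$ and an initial part of $Y$ well to the left of $Q_3$. The operation does not touch $X$, so $W\Omega$ is vacuum on $X$. By Lemma \ref{lem:unique} it is vacuum on $Q^c\cup F'$. This gives the first channel.

Both $\Omega$ and $W\Omega$ now purify $\omega_{Q^c\cup F'}$, up to a negligible error. So $W\Omega\approx W'\Omega$ for an isometry $W'$ from $Q\setminus F'$ to the original sites of $Q\setminus F$ and ancillas. The marginal of $W\Omega$ on the original sites of $F^c$ is $\omega_{F^c}$. Hence $W'$ gives the second channel.
\end{proof}

These channels act inside $Q$ and preserve the correlations with the purifying system $Q^c$. They therefore do the same for every vector that is vacuum on $Q$.

\begin{proof}[Proof of Proposition \ref{prop:ext}]
Refine the grid so that each square has a neighbourhood lying in a chart. We first show that $K'$ collapses to $K$. If $K'\setminus K$ contains squares, their sum is not a relative cycle. So one of them has an edge that lies neither in $K$ nor in another square, and we remove this square and edge. When no squares are left, $K'/K$ is a tree, and we remove its leaves one at a time. Thus $K'$ is obtained from $K$ by finitely many steps of two kinds.

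It suffices to treat one step, with the margin reduced from $\ep$ to an arbitrary $\ep'<\ep$. We take the mesh as unit of length and choose rational numbers $\ep'<\ep_1<\ep_2<\ep_3<\ep$.

\emph{Adding the edge from $(0,0)\in K$ to a new vertex $(1,0)$.} Use the first channel of Lemma \ref{lem:finger} with
\[
Q=[\ep_1,1+\ep_3]\times[-\ep_3,\ep_3],\quad F=[\ep_1,\ep_2]\times[-\ep_2,\ep_2],\quad F'=[\ep_1,1+\ep_1]\times[-\ep_1,\ep_1].
\]
Let $O=[-\ep_2,\ep_2]^2$.

\emph{Adding the square $[0,1]^2$ together with its top edge.} Use the second channel, with fingers attached to the top side:
\begin{gather*}
Q=[\ep_1,1-\ep_1]\times[\ep_1,1+\ep_3],\\
F=[\ep_2,1-\ep_2]\times[1+\ep_1,1+\ep_3],\qquad F'=[\ep_3,1-\ep_3]\times[\ep_3,1+\ep_3].
\end{gather*}
Let $O$ be the closed $\ep_3$-neighbourhood of the three old edges.

In both cases $Q\subset P^\ep\setminus K^{\ep'}$. The input of the channel is $O\cap Q\subset K^\ep$, and its output covers $(K')^{\ep'}\cap Q$. The rest of $(K')^{\ep'}$ lies in $K^\ep$.

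Under the hypothesis of (b), $\Psi$ is vacuum on the rectangle $Q$, so (b) follows. From (b) we get that locally vacuum states are vacuum on contractible planar complexes. Under the hypothesis of (a), $\Psi$ is therefore vacuum on $O$. The new state is then vacuum on the union of $O\setminus Q$ and the output region. This union is a neighbourhood of $(K')^{\ep'}\cap Q$, and nothing has changed outside $Q$. This proves (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loop}]
We return to the units of Section \ref{sec:surfaces}. Choose the rectangles of Lemma \ref{lem:glue} inside $g^\ep$, centred on $\gamma$ and of half-width $\ep/2$, with $Q_1$ spanning exactly $g$. The set $O=(\gamma\setminus g)^{3\ep/4}$ is a disc that embeds in the plane. By \eqref{eq:cluster}, a state that is vacuum on $O$ is also vacuum on the two blocks $(Q_4\setminus Q_1)^+$ in the chart around $g$.

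For (a), take $T=T_0\Pi_O$. For any $\Psi$, the vector $\Pi_O\Psi$ is vacuum on $O$. So $T\Psi$ is vacuum on $Q_4$ shrunk by $o(L)$. By \eqref{eq:tests} it is also locally vacuum on $O\setminus Q_3$. If $\Psi$ is locally vacuum on $\gamma^\ep$, then it is vacuum on $O^+$ and on $Q_3$, so $T\Psi\approx\Psi$.

For (b), let $\cG$ be the channel given by $U$. Every admissible input is vacuum on $O$, so the output $\tau$ does not depend on the input. It is locally vacuum by the argument just given. Now let $\sigma$ be locally vacuum on $\gamma^\ep$. After a negligible change it equals $\omega$ on $Q_2^+$. Apply Lemma \ref{lem:cut} and \eqref{eq:rec} to the cut
\[
(A,B,C)=\big(\gamma^{\ep/2}\setminus Q_2,\ Q_2\setminus Q_1,\ Q_1\big).
\]
This gives $F(\sigma_{ABC},\cR(\sigma_{AB}))\ge e^{-\kappa}$. By Lemma \ref{lem:glue}(b), $\cR(\sigma_{AB})$ is within $o(1)$ of $\tau$ on $\gamma^{\ep/4}$. We may therefore take $p_0=e^{-\kappa}/2$.
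\end{proof}

\begin{thebibliography}{99}

\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele, and R.~Sims. Automorphic equivalence within gapped phases of quantum lattice systems. \emph{Commun. Math. Phys.} 309:835--871, 2012.

\bibitem{BK} A.~Bols and B.~Kj\ae r. Sector theory of Levin--Wen models I: Classification of anyon sectors. arXiv:2511.21521.

\bibitem{BKM} A.~Bols, B.~Kj\ae r, and A.~Moon. The double semion state in infinite volume. arXiv:2306.13762.

\bibitem{BV} A.~Bols and S.~Vadnerkar. Classification of the anyon sectors of Kitaev's quantum double model. arXiv:2310.19661.

\bibitem{BR} O.~Bratteli and D.~W. Robinson. \emph{Operator Algebras and Quantum Statistical Mechanics 1}. Springer, second edition, 1987.

\bibitem{BHM} S.~Bravyi, M.~B. Hastings, and S.~Michalakis. Topological quantum order: stability under local perturbations. \emph{J. Math. Phys.} 51:093512, 2010.

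\bibitem{BPT} S.~Bravyi, D.~Poulin, and B.~Terhal. Tradeoffs for reliable quantum information storage in 2D systems. \emph{Phys. Rev. Lett.} 104:050503, 2010.

\bibitem{CNN} M.~Cha, P.~Naaijkens, and B.~Nachtergaele. On the stability of charges in infinite quantum spin systems. \emph{Commun. Math. Phys.} 373:219--264, 2020.

\bibitem{JRSWW} M.~Junge, R.~Renner, D.~Sutter, M.~M. Wilde, and A.~Winter. Universal recovery maps and approximate sufficiency of quantum relative entropy. \emph{Ann. Henri Poincar\'e} 19:2955--2978, 2018.

\bibitem{KO} K.~Kato and Y.~Ogata. From entanglement bootstrap to DHR theory. arXiv:2610.38821.

\bibitem{KKR} I.~H. Kim, A.~Kitaev, and D.~Ranard. Topological phases and extendible states. arXiv:2611.39255.

\bibitem{Kir} A.~Kirillov Jr. String-net model of Turaev--Viro invariants. arXiv:1106.6033.

\bibitem{Kit03} A.~Kitaev. Fault-tolerant quantum computation by anyons. \emph{Ann. Phys.} 303:2--30, 2003.

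\bibitem{Kit24} A.~Kitaev. Almost-idempotent quantum channels and approximate $C^*$-algebras. arXiv:2405.02434.

\bibitem{LW} M.~A. Levin and X.-G. Wen. String-net condensation: A physical mechanism for topological phases. \emph{Phys. Rev. B} 71:045110, 2005.

\bibitem{Naa} P.~Naaijkens. Localized endomorphisms in Kitaev's toric code on the plane. \emph{Rev. Math. Phys.} 23:347--373, 2011.

\bibitem{Nac} B.~Nachtergaele. The spectral gap for some spin chains with discrete symmetry breaking. \emph{Commun. Math. Phys.} 175:565--606, 1996.

\bibitem{Oga} Y.~Ogata. A derivation of braided $C^*$-tensor categories from gapped ground states satisfying the approximate Haag duality. \emph{J. Math. Phys.} 63:011902, 2022.

\bibitem{Shi} B.~Shi. Immersed figure-8 annuli and anyons. arXiv:2309.17155.

\bibitem{SHM} B.~Shi, J.-L. Huang, and J.~McGreevy. Remote detectability from entanglement bootstrap I: Kirby's torus trick. \emph{SciPost Phys.} 18, 2025.

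\bibitem{SKK} B.~Shi, K.~Kato, and I.~H. Kim. Fusion rules from entanglement. \emph{Ann. Phys.} 418:168164, 2020.

\bibitem{Tak} M.~Takesaki. \emph{Theory of Operator Algebras I}. Springer, 1979.

\bibitem{Wen} X.-G. Wen. Quantum orders in an exact soluble model. \emph{Phys. Rev. Lett.} 90:016803, 2003.

\bibitem{WN} X.-G. Wen and Q.~Niu. Ground-state degeneracy of the fractional quantum Hall states in the presence of a random potential and on high-genus Riemann surfaces. \emph{Phys. Rev. B} 41:9377--9396, 1990.

\bibitem{Win} A.~Winter. Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints. \emph{Commun. Math. Phys.} 347:291--313, 2016.

\bibitem{ZH} L.~Zou and J.~Haah. Spurious long-range entanglement and replica correlation length. \emph{Phys. Rev. B} 94:075151, 2016.

\end{thebibliography}

\end{document}
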